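\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}

\title{Distance-Regular Graphs from\\ $q$-Krawtchouk Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The radial Laplacian of a $Q$-polynomial distance-regular graph is an exactly
solvable Jacobi matrix of the kind studied by Odake and Sasaki. Bannai's
problem asks which of these matrices come from graphs. We treat the
$q$-Krawtchouk family, that is, graphs with classical parameters
$(N,b,0,\beta)$ and $b\ge2$. If the diameter $N$ exceeds an explicit absolute
constant, then $b$ is a prime power and
$\beta\in\{1,b^{1/2},b,b^{3/2},b^2\}$, so that the intersection array is that
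of a dual polar graph. Only the pairs $(b,\beta)=(2,8)$ and $(4,32)$ are left
undecided. No geometric hypothesis is made. The best earlier bound on $\beta$
grew exponentially with $N$. As a byproduct, every bipartite $Q$-polynomial
distance-regular graph of diameter at least $12$ has the intersection array
of a known graph.
\end{abstract}

\section{Introduction}

Odake and Sasaki \cite{os} derived the orthogonal polynomials of a discrete
variable from Jacobi matrices specified by two positive functions $B(x)$ and
$D(x)$. In finite dimensions these are the matrices of Leonard's duality
theorem \cite{leonard}, which has its origin in combinatorics. There $B(x)$ and
$D(x)$ count neighbours in a $Q$-polynomial distance-regular graph, and the
Hamiltonian is the radial part of the Laplacian. The matrices depend on
continuous parameters, whereas the known graphs of large diameter occur only at
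very special values. To explain this is Bannai's classification problem
\cite{bi,bcn,dkt}. Non-isomorphic graphs can share a Hamiltonian, and new
families continue to be found \cite{vdk,qxgk}. The first question is therefore
which Hamiltonians, or \emph{intersection arrays}, occur at all.

We answer this question in large diameter, apart from two pairs of parameters,
for the $q$-Krawtchouk Hamiltonian in the form given in \cite[\S5.3.2]{os}. It
has a base $b=q^{-1}$ and one further parameter $\beta$. Its known realisations
are the dual polar graphs of the finite classical groups and some graphs with
the same arrays.

A \emph{kite} is a complete graph on four vertices with one edge removed. If a
graph in this family has $\beta>1$ and no induced kite, it is a dual polar
graph \cite{cameron82}, \cite[Theorem 9.4.4]{bcn}. The difficulty is that
the intersection numbers are not known to exclude kites. They do so for
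$\beta=\sqrt b$ \cite{is}, but in the limiting case $b=1$ the Doob graphs
contain kites \cite{egawa}. With no hypothesis on kites, Metsch \cite{metsch}
bounded $\beta$ by a quantity of order $b^{2N}$, where $N$ is the diameter. Lv
and Koolen \cite{lk} improved this to order $b^{N+2}$. For $\beta=1$ the graph
is bipartite. Caughman \cite{caughman} reduced the bipartite $Q$-polynomial
graphs of diameter at least $12$ to this case, with $b$ an arbitrary integer.

Our approach is to show that kites are rare instead of excluding them. A
typical small configuration then behaves as it would in a dual polar graph,
and this is enough to determine the parameters. The starting points are two
identities of Terwilliger \cite{terw87,terw95,kite}. We also adapt the
counting proof of Higman's inequality for generalised quadrangles
\cite{cameron75}, the clique method used in \cite{metsch,lk}, and Gallagher's
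larger sieve \cite{gallagher}. To our knowledge the bound on kites, the use of
typical configurations and the resulting classification are new.

The plan is as follows. Section two introduces the Hamiltonian and states the
theorem. In section three we count kites and construct lines. Section four
bounds $\beta$, shows that $b$ is a prime power and completes the proof.
Section five lists the examples and treats bipartite graphs. Section six
contains comments. Appendix A gives the arithmetic part of the argument, and
Appendix B states the results that we quote.

\section{Hamiltonian}

Let $\Gamma$ be a finite connected graph with distance $d$ and diameter
$N\ge3$. Write $\Gamma_x(u)$ for the set of vertices at distance $x$ from $u$.
The graph is \emph{distance-regular} if, whenever $d(u,v)=x$, the vertex $u$
has exactly $D(x)$ neighbours in $\Gamma_{x-1}(v)$ and exactly $B(x)$
neighbours in $\Gamma_{x+1}(v)$. Its valency is $k=B(0)$. On functions of the
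distance from a fixed vertex, the Laplacian acts as
\begin{equation}
 \widetilde{\mathcal H}=B(x)(1-e^{\partial})+D(x)(1-e^{-\partial}),
 \qquad e^{\pm\partial}f(x)=f(x\pm1).
\end{equation}
This is the similarity transformed Hamiltonian of \cite{os}. The squared
ground state is the size of a sphere,
\begin{equation}
 \phi_0(x)^2=k_x:=|\Gamma_x(u)|=\prod_{y=0}^{x-1}\frac{B(y)}{D(y+1)}.
\end{equation}
The number $p^{x}_{ij}=|\Gamma_i(u)\cap\Gamma_j(v)|$ depends only on $i$, $j$
and $x=d(u,v)$.

Throughout the paper we assume that
\begin{equation}\label{BD}
 B(x)=\beta\bigl([N]-[x]\bigr),\qquad D(x)=[x],\qquad
 [x]:=\frac{b^x-1}{b-1},\qquad b\ge2 .
\end{equation}
One says that $\Gamma$ has \emph{classical parameters} $(N,b,0,\beta)$. Up to
the factor $b-1$, this is the Hamiltonian of \cite[\S5.3.2]{os} with $q=b^{-1}$
and $p=\beta b^N$. Its sinusoidal coordinate is $\eta(x)=1-b^{-x}$.

If $d(u,v)=x$, then $u$ has $k-B(x)-D(x)=(\beta-1)[x]$ neighbours in
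$\Gamma_x(v)$. In particular, two adjacent vertices have $\beta-1$ common
neighbours, and two vertices at distance $2$ have $b+1$. Thus $b$ and $\beta$
are positive integers.

\begin{theorem}\label{main}
Let $\Gamma$ be a distance-regular graph satisfying \eqref{BD}, with
$N\ge3\cdot10^5$. Then $b$ is a prime power, and one of the following holds.
\begin{itemize}
\item[\rm(i)] $\beta\in\{1,b^{1/2},b,b^{3/2},b^2\}$, and $\Gamma$ has the
intersection array of a dual polar graph.
\item[\rm(ii)] $(b,\beta)=(2,8)$ or $(4,32)$.
\end{itemize}
\end{theorem}

Every array in (i) occurs. No graph as in (ii) is known.

We write $\Delta_u$ for the graph induced on the neighbours of $u$. For
$d(u,v)=x$ put
\[
 C(u,v)=\Gamma_1(u)\cap\Gamma_{x-1}(v).
\]
When $x=2$ this is the set of common neighbours, and we denote it by $M(u,v)$.

The $Q$-polynomial property enters through two identities, whose sources are
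given in Appendix B. First, if $d(u,v)=x\ge2$, then for every vertex $w$
\begin{equation}\label{balanced}
 \sum_{y\in C(u,v)}b^{-d(w,y)}-\sum_{z\in C(v,u)}b^{-d(w,z)}
 =b\,[x-2]\bigl(b^{-d(w,u)}-b^{-d(w,v)}\bigr).
\end{equation}
Second, let $o,y,z$ be mutually adjacent. Let $\kappa(o;y,z)$ be the number of
common neighbours of $y$ and $z$ at distance $2$ from $o$; each of them
completes a kite. Then for $2\le x\le N$
\begin{equation}\label{kiteformula}
 \bigl|\Gamma_x(o)\cap\Gamma_{x-1}(y)\cap\Gamma_{x-1}(z)\bigr|
 =p^1_{x-1,x}\,\frac{[x-1]}{B(1)}\,\kappa(o;y,z).
\end{equation}

\section{Kites and Lines}

The results of this section hold for every $N\ge3$.

\subsection{Counting Kites}

\begin{lemma}\label{valency}
Let $d(u,v)=x\ge2$. Let $w$ be a neighbour of $u$ that has $f$ neighbours in
$C(u,v)$.
\begin{itemize}
\item[\rm(i)] If $d(w,v)=x-1$, then $f\le b$.
\item[\rm(ii)] If $d(w,v)=x$, then $f\le b+1$.
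\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be the number of $z\in C(v,u)$ with $d(w,z)=x-1$.

(i) The set $C(u,v)$ consists of $w$, its $f$ neighbours, and $[x]-1-f$
vertices at distance $2$ from $w$. The set $C(v,u)$ contains $C(v,w)$, whose
$[x-1]$ vertices are at distance $x-2$ from $w$. Of the other $b^{x-1}$
vertices, $g$ are at distance $x-1$ and the rest at distance $x$. Multiplying
\eqref{balanced} by $b^x$ gives
\[
 b^x+fb^{x-1}+([x]-1-f)b^{x-2}-b^2[x-1]-bg-(b^{x-1}-g)=b[x-2](b^{x-1}-b).
\]
This simplifies to $g=b^{x-2}f$. Since $g\le b^{x-1}$, we get $f\le b$.

(ii) Now every vertex of $C(v,u)$ is at distance $x-1$ or $x$ from $w$, and
\eqref{balanced} gives
\[
 fb^{x-1}+([x]-f)b^{x-2}-bg-([x]-g)=b[x-2](b^{x-1}-1).
\]
This simplifies to $g=b^{x-2}f+[x-2]$. Since $g\le[x]$, we get $f\le b+1$.
\end{proof}

The bound in (i) does not depend on $x$, while the factor $[x-1]$ in
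\eqref{kiteformula} grows exponentially. We compare them at $x=N$. For an edge
$oy$, let $\Lambda(o,y)$ be the graph induced on the $\beta-1$ common
neighbours of $o$ and $y$.

\begin{proposition}\label{fewkites}
For every edge $oy$,
\begin{equation}\label{K}
 K(o,y):=\sum_{z\in\Lambda(o,y)}\kappa(o;y,z)\le b^2\beta .
\end{equation}
Moreover, $K(o,y)$ is the number of ordered pairs of distinct non-adjacent
vertices in $\Lambda(o,y)$. At most $K(o,y)$ vertices are at distance $2$ from
$y$ in the graph $\Delta_o$.
\end{proposition}

\begin{proof}
Sum \eqref{kiteformula} over $z$, with $x=N$. The left side becomes the sum,
over the $p^1_{N-1,N}$ vertices $v\in\Gamma_N(o)\cap\Gamma_{N-1}(y)$, of the
number of neighbours of $y$ in $C(o,v)$. Each term is at most $b$ by
Lemma~\ref{valency}(i). Since $B(1)=\beta b[N-1]$, this proves \eqref{K}.

Let $z$ have degree $t$ in $\Lambda(o,y)$. Counting the $\beta-1$ common
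neighbours of $y$ and $z$ gives $\kappa(o;y,z)=\beta-2-t$. This is the number
of other vertices of $\Lambda(o,y)$ not adjacent to $z$. Counting the common
neighbours of $o$ and $z$ shows that it is also the number of neighbours of $z$
in $\Delta_o$ that are distinct from $y$ and not adjacent to $y$.
\end{proof}

\subsection{Lines}

Call a maximal clique a \emph{line} if it has more than $\frac12(\beta+b)+1$
vertices.

\begin{lemma}\label{lines}
Suppose that $\beta\ge2b^2+2b$. Then every edge lies in exactly one line, and
at most $2b^2$ common neighbours of its ends lie outside that line. For every
line $L$,
\begin{equation}\label{size}
 \beta-2b^2\le|L|-1\le\beta,\qquad |L|-1>\beta/2,\qquad |L|-1\ge b^2+4 .
\end{equation}
\end{lemma}

\begin{proof}
Fix an edge $oy$. Put $\Lambda=\Lambda(o,y)$ and $\mu=\frac12(\beta-b)$. Let
$\kappa_z$ be the number of other vertices of $\Lambda$ not adjacent to
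$z\in\Lambda$. Two non-adjacent vertices $z,z'$ have at most $b-1$ common
neighbours in $\Lambda$, so $\kappa_z+\kappa_{z'}\ge2\mu$. Hence the vertices
with $\kappa_z<\mu$ form a clique. Extend it to a maximal clique $Q$ of
$\Lambda$, and put $\sigma=|\Lambda\setminus Q|$.

A vertex $z\notin Q$ has $\kappa_z\ge\mu$. It is non-adjacent to some vertex of
$Q$, so it has at most $b-1$ neighbours in $Q$. It therefore has at least
$2\mu-\sigma$ non-neighbours in $Q$. Summing $\kappa_z$ over
$\Lambda\setminus Q$ and over $Q$, we obtain
\[
 b^2\beta\ \ge\ K(o,y)\ \ge\ \sigma\mu+\sigma\max(0,2\mu-\sigma).
\]
If $\sigma\ge\mu$, the right side is at least
$2\mu^2>\frac12\beta(\beta-2b)\ge b^2\beta$, which is impossible. So
$\sigma<\mu$. Then $2\sigma\mu\le b^2\beta$, and hence $\sigma\le2b^2$. The
clique $Q\cup\{o,y\}$ is maximal and has
$\beta+1-\sigma>\frac12(\beta+b)+1$ vertices. It is a line.

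Two distinct maximal cliques through an edge share at most $b+1$ vertices, and
their union has at most $\beta+1$. Their sizes add up to at most $\beta+b+2$,
so they cannot both be lines. Finally \eqref{size} follows from
$\sigma\le2b^2$ and $\frac12(\beta+b)\ge b^2+3$.
\end{proof}

The line through adjacent vertices $u$ and $v$ will be written
$\overline{uv}$.

\section{Determination of $b$ and $\beta$}

\subsection{Upper Bound on $\beta$}

In a generalised quadrangle with $s+1$ points on a line and $b+1$ lines on a
point, Higman's inequality says that $s\le b^2$. Our graph need not contain
such a quadrangle. We shall find an approximate one, on which the count can
still be carried out.

\begin{proposition}\label{bound}
If $N\ge110$, then $\beta<2b^2+2b$.
\end{proposition}

Suppose throughout this subsection that $N\ge110$ and $\beta\ge2b^2+2b$, so
that Lemma~\ref{lines} applies. Put $\eps=b^{-12}$. We say that $\beta$ is
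\emph{large} if $\beta\ge b^{20}$, and \emph{small} otherwise. Put $\varrho=2$
in the large case and $\varrho=3$ in the small case. In this subsection a
\emph{pair} is an ordered pair of vertices at distance $2$.

\paragraph{Good pairs}
A pair $(o,p)$ is \emph{good} if any two vertices of $M(o,p)$ are at distance
greater than $\varrho$ in $\Delta_o$ and also in $\Delta_p$. Otherwise it is
\emph{bad}.

Fix $o$. We count the $p$ for which two vertices $y,z\in M(o,p)$ are within
distance $\varrho$ in $\Delta_o$. There are $k$ choices of $y$. In the large
case, Proposition~\ref{fewkites} leaves at most $b^2\beta$ choices of $(z,p)$
with $z$ adjacent to $y$, and at most $b\cdot b^2\beta$ with $z$ not adjacent
to $y$. In the small case there are at most $\beta^3$ choices of $z$, and then
at most $\beta$ of $p$. We compare these numbers with
$k_2=k\beta b[N-1]/(b+1)$, use $[N-1]\ge b^{N-2}$, and allow for both ends of
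the pair. In either case,
\begin{equation}\label{badfraction}
 \text{the proportion of bad pairs is at most } b^{64-N}.
\end{equation}

Let $(o,p)$ be good. Each of the $b+1$ vertices of $M(o,p)$ has $\beta-1$
neighbours in $\Delta_o$. These neighbourhoods are disjoint and lie in
$\Gamma_2(p)$. Since $o$ has exactly $(b+1)(\beta-1)$ neighbours in
$\Gamma_2(p)$,
\begin{equation}\label{project}
 \text{each vertex of $\Gamma_1(o)\cap\Gamma_2(p)$ has exactly one neighbour
 in $M(o,p)$.}
\end{equation}

\paragraph{Regular pairs}
For a good pair $(o,p)$, the $b+1$ lines $\overline{om}$ with $m\in M(o,p)$ are
distinct. So are the lines $\overline{pm}$. Let $\Pi(o,p)$ be the set of the
lines $\overline{om}$, and put
\begin{align*}
 s(o,p)&=\max\{|L|-1:L\in\Pi(o,p)\},\\
 \Omega(o,p)&=\{p':(o,p')\text{ is good and }\Pi(o,p')=\Pi(o,p)\}.
\end{align*}
A \emph{move} from $(o,p)$ chooses $m\in M(o,p)$ and replaces $p$ by a vertex
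of $\overline{pm}\setminus\{m\}$, or $o$ by a vertex of
$\overline{om}\setminus\{m\}$. The result is again a pair, because $M(o,p)$
contains no edge. A given pair results from a move from at most
$2(b+1)\beta\le b^3\beta$ good pairs.

A good pair $(o,p)$, with $s=s(o,p)$, is called \emph{regular} if for every
$m\in M(o,p)$:
\begin{itemize}
\item[(R1)] the line $\overline{pm}$ contains at least $(1-\eps)s$ vertices of
$\Omega(o,p)$;
\item[(R2)] at most $\eps s$ vertices $o'\in\overline{om}\setminus\{m\}$ give a
bad pair $(o',p)$.
\end{itemize}

\begin{lemma}\label{regular}
The proportion of pairs that are not regular is at most $b^{88-N}$.
\end{lemma}

\begin{proof}
Let $(o,p)$ be good. Suppose that at most $\eps\beta/4$ bad pairs are reached
from it by a move in the large case, and none in the small case. We show that
$(o,p)$ is regular. Condition (R2) is clear from \eqref{size}.

Write $M(o,p)=\{m_0,\dots,m_b\}$, $L_j=\overline{om_j}$ and
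$R_i=\overline{pm_i}$. Fix $i\ne j$, and let $p'\in R_i\setminus\{p,m_i\}$ be
such that $(o,p')$ is good. The vertex $m_j$ is not adjacent to $p'$, since
otherwise $p'$ would be a common neighbour of $m_i$ and $m_j$ in $\Delta_p$. So
$d(m_j,p')=2$. By \eqref{project}, $m_j$ has exactly one neighbour
$m_j'\in M(o,p')$, and $m_j'\ne m_i$.

The map $p'\mapsto m_j'$ is injective. Indeed, if another vertex $p''$ had the
same image, it would be a common neighbour of $m_i$ and $m_j'$ in
$\Delta_{p'}$. If $m_j'\in L_j$ for all $j\ne i$, then $p'\in\Omega(o,p)$.

In the large case, Lemma~\ref{lines} shows that for each $j$ at most $2b^2$ of
the vertices $m_j'$ lie outside $L_j$. Hence
\[
 |R_i\cap\Omega(o,p)|\ge\beta-2b^2-\eps\beta/4-2b^3\ge(1-\eps)\beta,
\]
and (R1) holds.

In the small case, let $p',p''\in R_i\setminus\{p,m_i\}$ be distinct, with
images $m_j',m_j''$. Applying the argument above to $(o,p')$, we see that
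$m_j'$ has a neighbour $m\in M(o,p'')$. Then $m,m_j',m_j,m_j''$ is a walk of
length $3$ in $\Delta_o$. As $\varrho=3$, this forces $m=m_j''$. Thus $o$,
$m_j$ and all the $m_j'$ form a clique with $|R_i|$ vertices. It lies in a
line, which must be $L_j$. Therefore
$R_i\setminus\{m_i\}\subseteq\Omega(o,p)$ and $|L_j|\ge|R_i|$. Interchanging
$o$ and $p$ gives $|R_i|\ge|L_j|$. This holds for all $i\ne j$, and
$b+1\ge3$, so all these lines have the same size. Again (R1) holds.

By double counting, the number of good pairs that violate our supposition is
at most $4b^{15}$ times the number of bad pairs in the large case. It is at
most $b^{23}$ times that number in the small case. Now use
\eqref{badfraction}.
\end{proof}

\paragraph{Choice of the quadrangle}
There is a regular pair $(o,r)$ from which at most $\eps\beta/2$ non-regular
pairs are reached by one move, and at most $\eps\beta^2/4$ by two moves. Indeed,
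by double counting and Lemma~\ref{regular}, the proportion of pairs that fail
one of these three requirements is at most
\[
 (1+2b^{15}+4b^{18})\,b^{88-N}\le b^{109-N}<1 .
\]
Fix such a pair. Put $\Omega=\Omega(o,r)$, $s=s(o,r)$ and
$\Pi(o,r)=\{L_0,\dots,L_b\}$. Since $s>\beta/2$, the two exceptional sets have
at most $\eps s$ and $\eps s^2$ elements. Call $p\in\Omega$ regular if $(o,p)$
is regular.

For $p\in\Omega$, let $p_i$ be the vertex of $M(o,p)$ on $L_i$, and put
$R_i(p)=\overline{pp_i}$. If $p'\ne p$ lies in $\Omega\cap R_i(p)$, then
\begin{equation}\label{coordinates}
 p'_i=p_i,\qquad R_i(p')=R_i(p),\qquad p'_j\ne p_j\quad(j\ne i).
\end{equation}
The last assertion holds because $p_i$ and $p_j$ have no common neighbour in
$\Delta_p$. The non-adjacent vertices $p_0$ and $p_1$ have $b$ common
neighbours besides $o$, so
\[
 |\Omega|\le bs^2 .
\]
Call a line \emph{full} if it equals $R_i(p)$ for some $p\in\Omega$ and some
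$i\ge1$, and contains at least $(1-\eps)s$ vertices of $\Omega$. A vertex of
$\Omega$ lies on at most $b$ full lines, and a regular one lies on exactly
$b$. Hence there are at most $b^2s/(1-\eps)$ full lines.

\paragraph{The count}
Let $U$ be the set of regular vertices of $\Omega\cap R_1(r)$. By
\eqref{coordinates}, the map $u\mapsto u_0$ is injective on $U$. With (R1) this
gives $(1-2\eps)s\le|U|\le s$. For $u\in U$ put
\[
 T_u=\bigl(\Omega\cap R_0(u)\bigr)\setminus\{u\}.
\]
These sets are disjoint, since $p_0=u_0$ for $p\in T_u$. Let $X$ be the set of
regular vertices in their union. Then
\begin{equation}\label{Xsize}
 |X|\ge(1-2\eps)s\bigl((1-\eps)s-1\bigr)-\eps s^2
 \ge(1-6\eps)s(s-1)\ge s^2/2 .
\end{equation}

The lines $R_i(u)$ with $u\in U$ and $2\le i\le b$ are full and distinct. Let
$\mathcal L_0$ be the set of these lines, and $\mathcal L$ the set of all other
full lines. Then
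\begin{equation}\label{Lsize}
 |\mathcal L|\le\frac{b^2s}{1-\eps}-(b-1)(1-2\eps)s
 \le(1+4\eps)(b^2-b+1)s .
\end{equation}

For a full line $L$ put $t_L=|L\cap X|$. The sum of all the $t_L$ is $b|X|$.
Let $L=R_i(u')\in\mathcal L_0$. It meets each $T_u$ in at most one vertex, and
it misses $T_{u'}$. If $p\in L\cap T_u$, then $u$ and $p$ are adjacent common
neighbours of $u_0$ and $u'$, so the pair $(u_0,u')$ is bad. By (R2) for
$(o,u')$ we get $t_L\le\eps s$. With \eqref{Xsize}, it follows that
\begin{equation}\label{first}
 \sum_{L\in\mathcal L}t_L\ge b|X|-(b-1)\eps s^2\ge(1-2\eps)\,b|X| .
\end{equation}

Two vertices of $X$ on a full line are adjacent and belong to different sets
$T_u$. Let $p\in X\cap T_u$ and $u'\in U\setminus\{u\}$. The neighbours of $p$
in $T_{u'}$ are mutually adjacent vertices of $M(u'_0,p)$. There is at most one
of them if $(u'_0,p)$ is good, and there are at most $b+1$ in any case. By (R2)
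for $(o,p)$,
\[
 \sum_{L\in\mathcal L}t_L(t_L-1)\le|X|\,(s-1+b\eps s),
\]
and so
\begin{equation}\label{second}
 \sum_{L\in\mathcal L}t_L^2\le(1+b\eps)(s+b-1)\,|X| .
\end{equation}

Insert \eqref{Xsize}--\eqref{second} into the Cauchy--Schwarz inequality
$(\sum t_L)^2\le|\mathcal L|\sum t_L^2$. The result is
\[
 \frac{b^2(s-1)}{(b^2-b+1)(s+b-1)}
 \le\frac{(1+4\eps)(1+b\eps)}{1-10\eps}\le1+(b+15)\,b^{-12}.
\]
The left side increases with $s$, and $s\ge b^2+4$ by \eqref{size}. So it is at
least
\[
 1+\frac{2b-3}{(b^2-b+1)(b^2+b+3)} ,
\]
which exceeds $1+(b+15)b^{-12}$ for every $b\ge2$. This contradiction proves
Proposition~\ref{bound}.\qed

\subsection{The Base $b$}

\begin{proposition}\label{primepower}
Suppose that $\beta\le b^4$ and $N\ge22$, or that $\beta=1$ and $N\ge12$. Then
$b$ is a prime power.
\end{proposition}

\begin{proof}
Fix a vertex $o$. For $w\in\Gamma_4(o)$ put
$I_j=\Gamma_j(o)\cap\Gamma_{4-j}(w)$. We first choose $w$ so that
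\begin{equation}\label{linear}
 \text{two distinct vertices of $I_2$ have at most one common neighbour in
 $I_1$.}
\end{equation}
A violation consists of two neighbours $y,z$ of $o$, two of their common
neighbours $\ell,\ell'\in\Gamma_2(o)$, and a vertex $w$ at distance $2$ from
both $\ell$ and $\ell'$. Given $y$ and $z$, there are at most
$\max(b,\beta-1)$ candidates for $\ell$ and $\ell'$. Given $\ell$ and $\ell'$,
the number of $w$ is at most $p^1_{22}$ or $p^2_{22}$. With $a_x=(\beta-1)[x]$,
these numbers are
\begin{align*}
 p^1_{22}&=B(1)a_2/D(2)\le(\beta-1)k,\\
 p^2_{22}&=\frac{D(2)B(1)+a_2(a_2-a_1)+D(3)B(2)-k}{D(2)}
 \le(b+1)k+b(\beta-1)^2 .
\end{align*}
So at most $b^{14}k^3/4$ vertices $w$ violate \eqref{linear} if
$\beta\le b^4$, and at most $b^3k^3/4$ do so if $\beta=1$. On the other hand,
$B(x)\ge0.99k$ for $x\le3$ and $[2][3][4]<5b^6$, so $k_4\ge k^4/(6b^6)$. Since
$k>b^{N-1}$, a vertex $w$ satisfying \eqref{linear} exists under either
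hypothesis.

Regard $I_1$ as a set of $[4]$ points. Each of the $[3][4]/[2]$ vertices
$\ell\in I_2$ gives a block $M(o,\ell)$ of $b+1$ points. By \eqref{linear} and
\[
 \frac{[3][4]}{[2]}\,(b+1)b=[4]\bigl([4]-1\bigr),
\]
any two points lie in exactly one block.

A vertex $\pi\in I_3$ gives a set $C(o,\pi)$ of $[3]$ points. This set contains
the blocks of the $[3]$ neighbours of $\pi$ in $I_2$. These blocks cover all
its pairs of points, so $C(o,\pi)$ is a subspace and a projective plane of
order $b$.

Distinct vertices $\pi,\pi'\in I_3$ have at most $b+1$ common neighbours in
$I_2$. This is clear if they are non-adjacent, and it is
Lemma~\ref{valency}(ii) if they are adjacent. Thus they give distinct planes.
Each $\ell\in I_2$ has $b+1$ neighbours in $I_3$. The corresponding planes meet
pairwise in the block of $\ell$, so they cover $(b+1)+(b+1)b^2=[4]$ points.
Hence every block and every point outside it lie in a projective subplane. By
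the Veblen--Young theorem, $I_1$ is a projective space over a finite field,
whose order is $b$.
\end{proof}

\subsection{The Parameter $\beta$}

The last ingredient is the integrality of one multiplicity. Substitution in
\eqref{BD} shows that $(-\beta)^{-x}$ is an eigenvector of
$\widetilde{\mathcal H}$ with eigenvalue $k+[N]$. Its multiplicity in the
Laplacian is $\sum_xk_x\big/\sum_xk_x\beta^{-2x}$. In the notation of \cite{os}
this is the number of vertices times the normalisation constant $d_N^2$. We
have
\[
 k_x=\beta^x\,b^{x(x-1)/2}\,\frac{[N][N-1]\cdots[N-x+1]}{[1][2]\cdots[x]},
\]
so the $q$-binomial theorem gives
$\sum_xk_xt^x=\prod_{l=0}^{N-1}(1+b^l\beta t)$. Therefore
\begin{equation}\label{mult}
 \beta^N\prod_{l=1}^{N-1}\frac{1+b^l\beta}{\beta+b^l}\quad
 \text{is an integer.}
\end{equation}
The following statement is proved in Appendix A.

\begin{proposition}\label{arith}
Let $b\ge2$, $1\le\beta\le b^4$ and $N\ge3\cdot10^5$ be integers satisfying
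\eqref{mult}. Then $\beta=b^e$, where $2e$ is a non-negative integer.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition~\ref{bound} gives $\beta<2b^2+2b\le b^4$. By
Propositions~\ref{primepower} and \ref{arith}, $b$ is a prime power and
$\beta=b^e$ with $2e$ a non-negative integer. If $e$ is not an integer, then
$b$ is a square. If $e\le2$, we are in case (i); the graphs are listed in the
next section. If $e\ge\frac52$, then $b^{e-2}<2+2/b$. This leaves only
$(b,e)=(2,3)$ and $(4,\frac52)$.
\end{proof}

\section{Concrete Examples}

\subsection{Dual Polar Graphs}

The vertices of a dual polar graph are the maximal totally singular subspaces
of a non-degenerate form of Witt index $N$ over $\mathbb F_b$. Two of them are
adjacent when they meet in codimension one. These graphs satisfy \eqref{BD}
with the following values of $\beta$ \cite[\S9.4]{bcn}.
\begin{center}
\begin{tabular}{cll}
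$\beta$ & form & graph\\ \hline
$1$ & hyperbolic quadratic, dimension $2N$ & $D_N(b)$\\
$b^{1/2}$ & hermitian, dimension $2N$ & ${}^2A_{2N-1}(\sqrt b)$\\
$b$ & quadratic, dimension $2N+1$, or symplectic & $B_N(b)$, $C_N(b)$\\
$b^{3/2}$ & hermitian, dimension $2N+1$ & ${}^2A_{2N}(\sqrt b)$\\
$b^2$ & elliptic quadratic, dimension $2N+2$ & ${}^2D_{N+1}(b)$
\end{tabular}
\end{center}
Thus, for $N\ge3\cdot10^5$ and $b\notin\{2,4\}$, the Hamiltonian \eqref{BD}
comes from a graph if and only if it comes from a finite polar space.

\subsection{Bipartite Graphs}

For bipartite graphs a much smaller diameter suffices, and there is no
exception.

\begin{corollary}
A bipartite $Q$-polynomial distance-regular graph of diameter $N\ge12$ is the
$2N$-cycle, the $N$-cube or the folded $2N$-cube, or it has the intersection
array of $D_N(b)$ for a prime power $b$.
\end{corollary}

\begin{proof}
By Caughman's theorem (Appendix B), a graph other than the first three
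satisfies \eqref{BD} with $\beta=1$. Apply Proposition~\ref{primepower}.
\end{proof}

\section{Summary and Comments}

We have determined, in large diameter and up to two pairs $(b,\beta)$, which
$q$-Krawtchouk Hamiltonians are radial Laplacians of graphs. The $Q$-polynomial
property bounds the number of kites on an edge by a quantity independent of the
diameter. Typical pairs of vertices then generate approximate quadrangles,
which bound $\beta$. Typical intervals are projective spaces, which makes $b$ a
prime power. One multiplicity fixes the exponent in $\beta=b^e$. The constants
have not been optimised, and the large value of $N$ is needed only in
Appendix A.

Three matters are not settled here. First, we have not excluded $(2,8)$ and
$(4,32)$. For these pairs \eqref{K} is too weak to put each edge in a unique
line. Second, the theorem concerns intersection arrays. It does not assert that
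$\Gamma$ is a dual polar graph, and for $\beta=1$ this would be false, as the
Hemmeter graphs show \cite{bcn}. Third, the other families in Bannai's problem,
such as those containing the Grassmann graphs and the bilinear forms graphs,
are not treated.

\section*{Appendix A: Integrality of the Multiplicity}

We prove Proposition~\ref{arith}. We may assume that $\beta>1$. Put $h=\log b$
and
\[
 P=\prod_{l=1}^{N-1}(\beta+b^l),\qquad P'=\prod_{l=1}^{N-1}(1+b^l\beta),
\]
so that $P$ divides $\beta^NP'$. Let $v_p$ denote the exponent of the prime
$p$.

\paragraph{Primes dividing $P$}
A prime dividing $b\beta$ does not divide $P'$. These primes therefore
contribute at most $N\log\beta\le4Nh$ to $\log P$. Since
$\log P\ge\frac12N(N-1)h$,
\begin{equation}\tag{A.1}
 \sum_{p\nmid b\beta}v_p(P)\log p\ge\tfrac13N^2h .
\end{equation}

Let $p\nmid b\beta$, and let $e(p^j)$ be the order of $b$ modulo $p^j$. Call
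$p^j$ \emph{admissible} if $e(p^j)<2N$ and $-\beta$ is congruent to a power of
$b$ modulo $p^j$. Let $A_j$ and $A_j'$ be the numbers of factors of $P$ and of
$P'$ that are divisible by $p^j$. Then
\[
 v_p(P)=\sum_jA_j\le\sum_jA_j' .
\]
If $p^j$ divides both $\beta+b^l$ and $1+b^{l'}\beta$, then
$b^{l+l'}\equiv1\pmod{p^j}$, so $e(p^j)<2N$. Consequently either every $p^j$
with $A_j>0$ is admissible, or every $p^j$ with $A_j'>0$ is admissible. For
admissible $p^j$, both $A_j$ and $A_j'$ are at most
$N/e(p^j)+1\le3N/e(p^j)$. Together with (A.1), this gives
\begin{equation}\tag{A.2}
 S:=\sum_{p^j\ \text{admissible}}\frac{\log p}{e(p^j)}\ \ge\ \frac{Nh}{9}.
\end{equation}

\paragraph{Multiplicative dependence}
We now use the idea of the larger sieve. Suppose that $b$ and $\beta$ are
multiplicatively independent. Put $H=\lceil\sqrt{8N}\,\rceil$ and $n=H^2$. The
$n$ integers $b^i\beta^{i'}$ with $0\le i,i'<H$ are distinct and smaller than
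$b^{5H}$. Modulo an admissible $p^j$ they occupy at most $2e$ classes, where
$e=e(p^j)<n/4$. So at least $n^2/(2e)-n\ge n^2/(4e)$ ordered pairs of distinct
ones are congruent modulo $p^j$. Summing the logarithms of the absolute
differences of all pairs, we obtain
\[
 \tfrac14n^2S\le n^2\cdot5Hh .
\]
With (A.2) this gives $N\le180\lceil\sqrt{8N}\,\rceil$, which is false for
$N\ge3\cdot10^5$.

\paragraph{The exponent}
Hence $b=r^m$ and $\beta=r^u$, where $r\ge2$ is an integer and $m,u$ are
coprime positive integers with $u\le4m$. Put $t=m(N-1)-u$. By Zsigmondy's
theorem there is a prime $p$ modulo which $r$ has order $2t$. It divides
$\beta+b^{N-1}=r^u(1+r^t)$, and it does not divide $\beta$. So it divides a
factor $1+r^{ml+u}$ of $P'$. Then $ml+u$ is an odd multiple of $t$. But
$ml+u\le t+2u<3t$, so $ml+u=t$. Therefore $m$ divides $2u$, and $m\le2$.\qed

\section*{Appendix B: Results Quoted in the Text}

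\noindent$\circ$ \emph{Balanced set identity} \cite{terw87,terw95}.
Let $\Gamma$ be $Q$-polynomial with dual eigenvalues
$\theta^*_0,\dots,\theta^*_N$, and let $d(u,v)=x\ge1$. For all $i,j$ and every
vertex $w$,
\[
 \sum_{y\in\Gamma_i(u)\cap\Gamma_j(v)}\theta^*_{d(w,y)}
 -\sum_{z\in\Gamma_j(u)\cap\Gamma_i(v)}\theta^*_{d(w,z)}
 =p^x_{ij}\,\frac{\theta^*_i-\theta^*_j}{\theta^*_0-\theta^*_x}\,
 \bigl(\theta^*_{d(w,u)}-\theta^*_{d(w,v)}\bigr).
\]
A graph satisfying \eqref{BD} is $Q$-polynomial, with $\theta^*_x$ a
non-constant affine function of $b^{-x}$ \cite[\S8.4]{bcn}. The choice
$(i,j)=(1,x-1)$ gives \eqref{balanced}.

\medskip\noindent$\circ$ \emph{Kite formula} \cite[Theorem 2.11]{kite},
\cite[\S3]{gk}.
Let $\Gamma$ have classical parameters with base $b$, and let $y,o,z$ be
mutually adjacent. Put
$n_i=|\Gamma_i(y)\cap\Gamma_{i+1}(o)\cap\Gamma_{i+1}(z)|$. Then
\[
 n_i=p^1_{i,i+1}\Bigl(\frac{[i]\,n_1}{B(1)}-b[i-1]\Bigr),\qquad1\le i\le N-1 .
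\]
Take $i=x-1$, subtract from $p^1_{i,i+1}$, and use $\kappa(o;y,z)=B(1)-n_1$.
This gives \eqref{kiteformula}.

\medskip\noindent$\circ$ \emph{Multiplicities} \cite[Theorem 4.1.4]{bcn}.
If $\widetilde{\mathcal H}f=\mathcal Ef$ and $f(0)=1$, then $\mathcal E$ is an
eigenvalue of the Laplacian, with multiplicity
$\sum_xk_x\big/\sum_xk_xf(x)^2$.

\medskip\noindent$\circ$ \emph{Veblen--Young theorem}, with Wedderburn's
theorem.
Suppose that in a finite linear space every block has at least three points,
and any three non-collinear points lie in a proper subspace that is a
projective plane. If there is more than one block, the space is a projective
space over a finite field.

\medskip\noindent$\circ$ \emph{Zsigmondy's theorem} \cite{zsigmondy}.
For integers $r\ge2$ and $n>6$ there is a prime modulo which $r$ has order $n$.

\medskip\noindent$\circ$ \emph{Caughman's theorem} \cite{caughman}.
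A bipartite $Q$-polynomial distance-regular graph of diameter $N\ge12$ is the
$2N$-cycle, the $N$-cube or the folded $2N$-cube, or it satisfies \eqref{BD}
with $\beta=1$ and an integer $b\ge2$.

\end{document}
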